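\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\nn}[2]{\|#1\|_{[#2]}}
\newcommand{\av}[2]{[\![#1]\!]_{#2}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[BO and ILW without spatial decay]{Sharp global well-posedness for the
Benjamin--Ono and intermediate long wave equations without spatial decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Benjamin--Ono and intermediate long wave equations are
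globally well-posed in a scale of uniformly local spaces $X^s$ for all $s>0$.
No decay, periodicity, smallness, or spectral hypothesis is required. For
example, the initial data may be the sum of any bounded H\"older continuous
function and any element of $H^r(\R)$ with $r>-\frac12$.

The threshold is sharp. Both equations exhibit norm inflation in $X^0$, and
for the Benjamin--Ono equation this occurs even for data that are small in
$L^\infty$.

The proof shares a feature with that of Laurens for KdV with a nondecaying
background: functionals built from the resolvent of the Lax operator need not
be conserved, provided that they obey a Gr\"onwall inequality uniformly in the
spectral parameter.
\end{abstract}

\maketitle

\section{Introduction}

The Benjamin--Ono (BO) equation \cite{Ben,Ono} and the intermediate long wave
(ILW) equation \cite{Jos} describe long internal waves in a stratified fluid
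of infinite and finite depth, respectively. We write them together as
\begin{equation}\label{eq}
\partial_tu=\partial_x\big(|D|u-u^2\big)+Qu,\qquad
Q:=\partial_x\big(D\coth(\delta D)-|D|\big).
\end{equation}
Here $u$ is real-valued, $D=-i\partial_x$, and $0<\delta\le\infty$ is the
depth. BO is the case $\delta=\infty$, for which $Q=0$. The transport term
$-\delta^{-1}\partial_xu$ usually included in ILW has been removed by passing
to a moving frame.

For decaying and periodic data, much is known about the Cauchy problem. Real
data in $H^\infty=\bigcap_rH^r(\R)$ launch unique solutions in
$C^\infty(\R;H^\infty)$ \cite{ABFS}; we call these \emph{$H^\infty$
solutions}. After many intermediate advances (for example \cite{Tao,IK}), BO
was shown to be globally well-posed in $H^r$ for all $r>-\frac12$, on the
circle in \cite{GKT} and on the line in \cite{KLV}. For ILW, well-posedness in
$L^2$ was proved in \cite{IS,CLOP}, \emph{a priori} bounds for $r>-\frac12$ in
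\cite{CFLOP,HKV}, and well-posedness on the circle for $r>-\frac12$ in
\cite{GL}.

Bores, superpositions of wave trains with incommensurate periods, and
irregular wave fields fit neither setting. Bore-like data and data in Zhidkov
spaces were studied in \cite{ILS,Gal}, and local well-posedness of BO near a
class of bounded backgrounds in \cite{Joc}. For quasi-periodic data there are
local results \cite{AA,Pap,Sch} and a long-time result \cite{Wan}. Aitzhan and
Ambrose \cite{AA} raise the question of global existence, and explain why the
classical conservation laws do not answer it. The result closest to ours is
due to Zhao \cite{Zha}, who proved local well-posedness for a family of
equations including \eqref{eq}, with no assumption on the behavior at
infinity. We use a variant of his spaces.

\begin{dfn}\label{d:X}
Let $p_\ell(x)=\frac1\pi\frac{\ell}{x^2+\ell^2}$ be the Poisson kernel, and
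let $P_N$, $N=1,2,4,\dots$, be the inhomogeneous Littlewood--Paley
projections. Set
\[
\nn f\ell^2:=\sup_{a\in\R}\int|f(x)|^2p_\ell(x-a)\,dx,\qquad
\|u\|_{X^s}:=\sup_NN^s\nn{P_Nu}N .
\]
The space $X^s$ consists of the real tempered distributions with
$\|u\|_{X^s}<\infty$ and $N^s\nn{P_Nu}N\to0$ as $N\to\infty$. With $s$
understood, we write $u_n\wto u$ if $\sup_n\|u_n\|_{X^s}<\infty$ and
$u_n\to u$ as distributions.
\end{dfn}

Thus waves of frequency $N$ are measured by their mean square over intervals
of length $N$, which is roughly the distance they travel in unit time. In this
notation, the local theory of \cite{Zha} corresponds to $s>2$. Our main result
is global in time and covers every $s>0$.

\begin{thm}[Global well-posedness]\label{t:main}
Fix $0<\delta\le\infty$ and $s>0$. There is a unique map
$\Phi:\R\times X^s\to X^s$ with the following two properties:
\begin{enumerate}
\item[(i)] If $u_0\in H^\infty$, then $\Phi(t,u_0)$ is the $H^\infty$ solution
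of \eqref{eq} with data $u_0$.
\item[(ii)] If $t_n\to t$ and $u_n\wto u$ with $u_n,u\in X^s$, then
$\Phi(t_n,u_n)\wto\Phi(t,u)$.
\end{enumerate}
This map is jointly continuous in the norm topology and is bounded on bounded
sets. It is a one-parameter group, commutes with translations, and does not
depend on $s$. For $s>\frac12$, its orbits solve \eqref{eq} in the sense of
distributions.
\end{thm}

For $s\le\frac12$ the elements of $X^s$ need not be locally square integrable.
As in \cite{GKT,KLV}, solutions are then understood as the unique limits of
smooth ones. The following corollary gives some concrete classes of data.

\begin{cor}[Rough bounded backgrounds]\label{c:data}
Let $0<\eta\le1$ and $r>-\frac12$. Suppose that $V$ and $q$ are real,
$q\in H^r(\R)$, $\nn V1<\infty$, and $\nn{V(\cdot+a)-V}1\lesssim|a|^\eta$.
Then Theorem~\ref{t:main} applies to $u_0=V+q$ for
$0<s<\min\{\eta,r+\frac12\}$.

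If $u_0(x)=F(\omega x)$ with $F\in C^\eta(\R^d/\Z^d)$ and $\omega\in\R^d$,
then for $0<s<\eta$ the solution remains quasi-periodic:
$u(t,\cdot+a)=F_t(\omega a)$ for some $F_t\in C(\R^d/\Z^d;X^s)$.
\end{cor}

Every bounded H\"older function is an allowed choice of $V$. So are a sharp
step and the sum of incommensurate square waves considered for KdV in
\cite{CKV}. Some regularity is necessary, however.

\begin{thm}[Sharpness]\label{t:sharp}\leavevmode
\begin{enumerate}
\item[(i)] Let $\delta=\infty$, and fix $\chi\in C_c^\infty(\R;[0,1])$ with
$\chi(0)=1$. For every sufficiently small $\eps>0$, the $H^\infty$ solutions
with data $u_n(0,x)=\eps\chi(x/n)\cos(x^2/4)$ satisfy
\[
\int\frac{u_n(1,x)}{1+x^2}\,dx\to-\infty\quad\text{as }n\to\infty .
\]
\item[(ii)] For every $0<\delta\le\infty$, there are $H^\infty$ solutions
$u_n$ of \eqref{eq} and times $t_n\to0$ with $\|u_n(0)\|_{X^0}\to0$ and
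$\|u_n(t_n)\|_{X^0}\to\infty$.
\end{enumerate}
\end{thm}

Large nondecaying data have been treated globally for some other integrable
equations. Kotani \cite{Kot} constructed the KdV flow for smooth ergodic data.
For the cubic Schr\"odinger equation, global flows in modulation spaces were
obtained in \cite{KWXZ} and, in the defocusing case, by Klaus \cite{Kla}. Like
\cite{Kla}, we average a nonnegative density over large windows. These works
rely on the Weyl theory of a differential Lax operator. The Lax operator of BO
is instead the nonlocal operator $L=D-\Pi u$ on the Hardy space, where $\Pi$
is the Szeg\H o projection. Its conserved quantities are built from the
function $\Pi u$, which is not even defined for general bounded $u$.

Our argument has a parallel in the work of Laurens \cite{Lau}, who adapted the method
of commuting flows \cite{KV} to $H^{-1}(\R)$ perturbations of certain
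nondecaying KdV solutions. The background destroys the conservation of the
functional $\alpha(\kappa)$ associated with the resolvent of the Lax operator.
Laurens showed that a Gr\"onwall inequality is an adequate substitute, as long
as the remaining parameters can be tied to $\kappa$ so that the rate is
uniform. This yields global bounds, together with the control of high
frequencies that turns weak convergence into strong convergence. (For decaying
solutions of ILW, a related Gr\"onwall argument appears in \cite{CFLOP}.) Our
proof has a similar outline. However, we have no background solution to subtract, and
we do not use approximate flows. Two new ingredients take their place.

The first is a local version of $\alpha$. We apply functions of $L$ to the
reproducing kernels $k_w(x)=(x-w)^{-1}$, where $w=a-iy$ and $y>0$. The density
$\rho=\|\kappa L^m(L+i\kappa)^{-m}k_w\|^2$ satisfies a linear balance law in
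$(t,a,y)$. We average it over a window of width $\kappa$, placed at a large
height $R$. The resulting quantity controls $\nn{P_\kappa u}\kappa$, and it
grows at a rate that is independent of both $\kappa$ and $R$.

The second is a uniqueness argument for weak limits. Given two limits with the
same data, we compose the Lax propagator of one with the inverse propagator of
the other. A second Gr\"onwall argument, this time in operator norm, shows that
the composition commutes with $x$, which forces the limits to agree. Here we
use the commutation relation between $x$ and the Lax pair that underlies
G\'erard's explicit formula for BO \cite{Ger}.

Section~\ref{s:lax} collects the facts we need about the Lax operator. In
Section~\ref{s:alpha} we define the localized functionals and derive their
balance law, which we use in Section~\ref{s:apriori} to bound solutions in
$X^s$. Section~\ref{s:weak} establishes convergence in the sense of
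distributions, and Section~\ref{s:wp} completes the proofs of
Theorem~\ref{t:main} and Corollary~\ref{c:data}. Theorem~\ref{t:sharp} is
proved in Section~\ref{s:chirp}.

\section{The Lax operator}\label{s:lax}

We use $\hat f(\xi)=(2\pi)^{-1/2}\int e^{-ix\xi}f\,dx$ and
$\jb{f,g}=\int f\bar g\,dx$. An unadorned norm is that of $L^2$, or the
operator norm on $L^2$. We set $\jb\xi=1+|\xi|$ and
$\|f\|_{H^\sigma_\kappa}=\|(|D|+\kappa)^\sigma f\|$. The letters
$K,M,N,R,\kappa$ denote elements of $\{1,2,4,\dots\}$. The symbol of $P_1$ is
a smooth even function $\psi$, equal to $1$ on $[-1,1]$ and supported in
$[-2,2]$. For $N\ge2$ the symbol of $P_N$ is $\psi(\xi/N)-\psi(2\xi/N)$.
Implicit constants may depend on $\delta$ and on the exponents involved.

Since $p_\ell*p_{\ell'}=p_{\ell+\ell'}$, and $p_\ell\le(\ell'/\ell)p_{\ell'}$
for $\ell\le\ell'$, we have
\begin{equation}\label{scales}
\nn f{\ell'}\le\nn f\ell\le(\ell'/\ell)^{1/2}\nn f{\ell'}
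\quad\text{for }\ell\le\ell'.
\end{equation}
These norms are translation invariant, so convolution with an integrable
kernel is bounded on each of them. In particular,
$\nn{\partial^jP_Nu}\ell\lesssim N^j\nn{P_Nu}\ell$ for $j\ge0$, and also for
$j=-1$ if $N\ge2$. Applying
$\|f\|_{L^\infty(I)}^2\lesssim\|f\|_{L^2(I)}\|f\|_{H^1(I)}$ on unit intervals
gives
\begin{equation}\label{bern}
\|P_Nu\|_{L^\infty}\lesssim N^{1/2}\nn{P_Nu}1,\qquad
\|vP_Nf\|\lesssim N^{1/2}\nn v1\|P_Nf\| .
\end{equation}

We write $U(a,y):=\sum_N(p_y*P_Nu)(a)$ for the harmonic extension of $u$. When
localized to frequency $N$, the operators $e^{-y|D|}$ and $\partial^jQ$ have
integrable kernels whose norms decay rapidly in $N$. (For $N=1$, note that the
symbols are Lipschitz and compactly supported.) Therefore
\begin{equation}\label{UQ}
\begin{gathered}
\|U(\cdot,y)\|_{L^\infty}+\|Qu\|_{W^{j,\infty}}
\lesssim_{y,j}\sum_NN^{-2}\nn{P_Nu}1,\\
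\nn{\partial^jQu}\ell\lesssim_j\sum_NN^{-2}\nn{P_Nu}\ell
\quad\text{uniformly in }\ell.
\end{gathered}
\end{equation}

By the Arzel\`a--Ascoli theorem, each set $\{u:\|u\|_{X^s}\le C\}$ is compact
and metrizable in the topology of distributions. Convergence in this set is
equivalent to locally uniform convergence of every $P_Nu$, and it implies
pointwise convergence of $U$ and of $Qu$. Note also that $U$ determines $u$.

Let $\Pi=1_{[0,\infty)}(D)$ and $H^\sigma_+=\Pi H^\sigma$. On $L^2_+=H^0_+$ we
define
\[
T_uf:=\Pi(uf),\qquad L=L_u:=D-T_u .
\]
For real $u\in H^\infty$, the operator $L$ is self-adjoint and $L^j$ has
domain $H^j_+$. For rougher $u$, the next lemma defines $L$ as a map
$H^{1/2}_+\to H^{-1/2}_+$. Given $0<\theta<\frac12$, let
\[
b_\kappa(u):=\sup_M\,(M+\kappa)^{\theta-\frac12}\nn{P_Mu}1 .
\]
Then $b_\kappa(u)\le b_1(u)\le\|u\|_{X^\theta}$ and
$b_1(u)\le\kappa^{\frac12-\theta}b_\kappa(u)$.

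\begin{lem}[Form bound]\label{l:form}
We have
\[
|\jb{uf,g}|\le C_\theta\kappa^{-\theta}b_\kappa(u)
\|f\|_{H^{1/2}_\kappa}\|g\|_{H^{1/2}_\kappa}.
\]
In particular, if $C_\theta b_\kappa(u)\le\frac12\kappa^\theta$, then
$\frac12(D+\kappa)\le L+\kappa\le\frac32(D+\kappa)$.
\end{lem}

\begin{proof}
By \eqref{bern},
\begin{equation}\label{tri}
|\jb{uP_Kf,P_Ng}|\lesssim\|P_Kf\|\,\|P_Ng\|
\sum_M\min\{K,M,N\}^{1/2}\nn{P_Mu}1 ,
\end{equation}
where the sum is restricted so that the two largest of $K,M,N$ are comparable.
By symmetry we may assume $K\le N$. The sum is then
$\lesssim b_\kappa(u)K^{1/2}(N+\kappa)^{\frac12-\theta}$, and the claim
follows from
\[
\sum_{K\le N}\Big(\frac K{K+\kappa}\Big)^{1/2}(N+\kappa)^{-\theta}
\lesssim\kappa^{-\theta}.\qedhere
\]
\end{proof}

\begin{lem}[Equivalence of norms]\label{l:equiv}
For real $u\in H^\infty$ we have
\begin{equation}\label{N}
\|\jb L^\tau f\|\approx\|f\|_{H^\tau}
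\quad\text{for }f\in H^\tau_+\text{ and }|\tau|\le\sigma .
\end{equation}
If $\sigma=\frac12$, the constants depend on $u$ only through a bound on
$b_1(u)$. If $s>0$ and $\frac12\le\sigma<s+\frac12$, they depend on $u$ only
through a bound on $\|u\|_{X^s}$.
\end{lem}

\begin{proof}
By duality and interpolation it suffices to treat $\tau=\sigma$. The case
$\sigma=\frac12$ follows from Lemma~\ref{l:form} with $\kappa$ large.

Now let $\frac12<\sigma<s+\frac12$. We have
$\nn{P_Mu}1\lesssim M^{\frac12-s}$. Hence the sum in \eqref{tri}, multiplied
by $K^{\eps-\sigma}N^{\sigma-1}$, is bounded by a constant times
\[
N^{\sigma-s-\frac12+\eps}\ \text{ if }K\ll N,\qquad
K^{\eps-s}\ \text{ if }N\ll K,\qquad
N^{\eps-\min\{s,\frac12\}}\ \text{ if }K\approx N .
\]
For small $\eps>0$ these bounds are summable in $K$ and $N$, so
$T_u:H^{\sigma-\eps}_+\to H^{\sigma-1}_+$ is bounded. The operator
$(D+\kappa)^{-1}:H^{\sigma-1}_+\to H^{\sigma-\eps}_+$ has norm
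$O(\kappa^{-\eps})$. By a Neumann series,
$L+\kappa:H^\sigma_+\to H^{\sigma-1}_+$ is therefore an isomorphism for large
$\kappa$, with controlled bounds. Thus the equivalence at exponent $\sigma-1$
implies it at exponent $\sigma$, and we conclude by induction.
\end{proof}

We turn to the Lax pair, which goes back to \cite{BK,Nak}. In the form given in
\cite[Th.~2]{Ger}, it states that
$[i(T_{|D|u}-T_u^2),L]=-T_{\partial(|D|u-u^2)}$ for real $u\in H^\infty$. Set
$\mc P:=i(T_{|D|u}-T_u^2+L^2)$, which is skew-adjoint with domain $H^2_+$.
Expanding $L^2$, and writing $u_+=\Pi u$ and $u_-=\overline{u_+}$, we find
\begin{equation}\label{P}
\mc Pf=iD^2f-2\partial\Pi(uf)+2u_+'f=if''+2Lf'-2T_{u_-'}f .
\end{equation}
Along an $H^\infty$ solution of \eqref{eq}, we then have
\begin{equation}\label{lax}
\partial_tL=[\mc P,L]-T_h,\qquad h:=Qu .
\end{equation}
The map $t\mapsto\mc P(t)$ is smooth with values in the bounded operators
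$H^2_+\to L^2_+$. Kato's theorem \cite{Kat} thus provides unitary operators
$W(t)$ on $L^2_+$ that map $H^2_+$ onto itself, such that $W(0)=1$ and
$W(t)f\in C_tH^2\cap C^1_tL^2$ solves $\partial_tWf=\mc PWf$ for each
$f\in H^2_+$.

\begin{prop}\label{p:W}
For an $H^\infty$ solution of \eqref{eq}, the operator
$\Lambda(t):=W(t)^*L_{u(t)}W(t)$ satisfies
\begin{equation}\label{R1}
\Lambda(t)=L_{u(0)}-\int_0^t\big(W^*T_{Qu}W\big)(\tau)\,d\tau .
\end{equation}
Moreover, $W(t)$ maps $Y_0:=\{f\in H^2_+:xf\in L^2\}$ onto itself, and on this
space
\begin{equation}\label{R2}
xW(t)=W(t)\Big(x-2\int_0^t\Lambda(\tau)\,d\tau\Big).
\end{equation}
\end{prop}

For BO, \eqref{R2} is the adjoint of an identity in \cite{Ger}.

\begin{proof}
Differentiating $\jb{LWf,Wg}$ and using \eqref{lax} gives \eqref{R1} on
$H^2_+$, which is a core for both sides.

The function $x_\eps=(e^{i\eps x}-1)/(i\eps)$ preserves $H^2_+$ for $\eps>0$,
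and
\[
[x_\eps,\phi(D)]=e^{i\eps x}\,\frac{\phi(D)-\phi(D+\eps)}{i\eps}.
\]
We apply this to the symbols $i\xi^2$ and $i\max\{\xi,0\}$ in the first formula
of \eqref{P}. It follows that the operators $[x_\eps,\mc P]:H^2_+\to L^2_+$
are uniformly bounded and converge strongly to $-2D+2T_u=-2L$ as $\eps\to0$.
So for $f\in H^2_+$,
\[
W^*x_\eps Wf-x_\eps f=\int_0^tW^*[x_\eps,\mc P]Wf\,d\tau
\to-2\int_0^t\Lambda f\,d\tau .
\]
Finally, $x_\eps f$ converges in $L^2$ if and only if $xf\in L^2$, and then
the limit is $xf$.
\end{proof}

\section{The localized functionals}\label{s:alpha}

For $w=a-iy$ with $y>0$, let $k=k_w:=(x-w)^{-1}$. Its Fourier transform is
$-i\sqrt{2\pi}e^{-iw\xi}1_{\xi>0}$, and
\begin{equation}\label{k}
|k(x)|^2=\tfrac\pi yp_y(x-a),\qquad
\jb{Lk,k}=\big(\tfrac1{2y}-U(a,y)\big)\|k\|^2 .
\end{equation}
For $y\ge1$ we have $|\partial^jk|\lesssim_j|k|\le1$. We will also use the
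Blaschke factor
\[
\Theta:=\frac{x-\bar w}{x-w}=1-2iyk .
\]

Fix a height $R$ and a time $0\le t\le R$. For a family $F=F_w$ of elements of
$L^2$, define
\[
\av F\ell^2:=\sup_{a_0\in\R}\int_{R+t}^\infty\!\int_\R
\|F_{a-iy}\|^2\,p_\ell(a-a_0)\,e^{-y/R}\,da\,dy .
\]
These seminorms also obey \eqref{scales}. For $F=vk$, the inner integral
equals $\frac\pi ye^{-y/R}(p_{\ell+y}*|v|^2)(a_0)$. Consequently,
\begin{equation}\label{vk}
\av{vk}\ell\approx\nn v{\ell+R}
\end{equation}
with absolute constants; for the lower bound, restrict to $2R\le y\le3R$.

In the rest of this section $u\in H^\infty$ is real, and all constants are
independent of $R$. Let $E_K$ be the spectral projection of $L$ onto
$\{K/2<|\lambda|\le K\}$ for $K\ge2$, and let $E_1$ be the projection onto
$[-1,1]$. For integers $m\ge1$ we define
\begin{gather*}
G_\kappa:=(L+i\kappa)^{-1},\qquad Z_\kappa:=LG_\kappa=1-i\kappa G_\kappa,\\
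\alpha_m(\kappa):=\kappa\av{Z_\kappa^mk}\kappa,\qquad
\beta(K):=K\av{E_Kk}K .
\end{gather*}
By the spectral theorem and \eqref{scales},
\begin{equation}\label{beta}
\begin{gathered}
\beta(1)\lesssim1,\qquad\beta(K)\lesssim_m\alpha_m(K)\ \text{ for }K\ge2,\\
\av{E_KLk}\ell\le K\av{E_Kk}\ell\le\max\{1,K/\ell\}^{1/2}\beta(K).
\end{gathered}
\end{equation}
The next two lemmas compare these quantities with the Littlewood--Paley pieces
of $u$.

\begin{lem}\label{l:upper}
Suppose that \eqref{N} holds with $\sigma\ge\frac12$, and let
$0\le\tau\le\min\{\sigma,m-1\}$. Then
\[
\alpha_m(\kappa)\lesssim\kappa^{-\tau}
+\sum_M\min\{M/\kappa,1\}^\tau\nn{P_Mu}M ,
\]
where the constant depends on $u$ only through those in \eqref{N}.
\end{lem}

\begin{proof}
Write $\kappa Z_\kappa^mk=\phi(L)Lk$ with
$\phi(\lambda)=\kappa\lambda^{m-1}(\lambda+i\kappa)^{-m}$. By \eqref{N},
\begin{equation}\label{phi}
\|\phi(L)f\|\lesssim
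\min\big\{\kappa^{-\tau}\|f\|_{H^\tau},\ \kappa^{1/2}\|f\|_{H^{-1/2}}\big\}.
\end{equation}
Next, we claim that
$\av{\jb D^r(kP_Mu)}\kappa\lesssim M^r\nn{P_Mu}\kappa$ for $r\ge-1$. For
integers $r\ge0$, this follows from the product rule and \eqref{vk}. For
$r=-1$ and $M\ge2$, put $v=\partial^{-1}P_Mu$ and write $kP_Mu=(kv)'-k'v$. The
other exponents follow by H\"older's inequality.

Now expand $Lk=Dk-\sum_M\Pi(kP_Mu)$. We use the first bound in \eqref{phi} for
$Dk$ and for $M\le\kappa$, and the second for $M>\kappa$. An application of
\eqref{scales} finishes the proof.
\end{proof}

\begin{lem}\label{l:lower}
Let $\sigma\ge\frac12$, and let $\mu_N$ be the Fourier multiplier with symbol
$\min\{(\jb\xi/N)^\sigma,(N/\jb\xi)^{1/2}\}$. Then, with a constant independent
of $u$,
\[
\nn{P_Nu}{\ell+R}\lesssim N^{-\sigma}+\av{\mu_NLk}\ell .
\]
\end{lem}

\begin{proof}
Let $y\ge1$ and $g=uk$. As $u=(x-w)g$, we have
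$kP_Nu=P_Ng+k[P_N,x]g$. The symbols of $P_N$ and $[P_N,x]$ are bounded and are
supported where $\mu_N(\xi)\approx1$. Hence $\|kP_Nu\|\lesssim\|\mu_Ng\|$.

Since $u$ is real, $\bar g=\overline\Theta g$. The Fourier transform of
$\overline\Theta$ is supported in $(-\infty,0]$, so
$\Pi\bar g=\Pi(\overline\Theta\,\Pi g)$. We also have
$\mu_N(\xi+\xi')\le\jb{\xi'}^\sigma\mu_N(\xi)$ and
$\int\jb{\xi}^\sigma y|\hat k|\,d\xi\lesssim1$. Young's inequality therefore
gives
\[
\|\mu_N(1-\Pi)g\|=\|\mu_N\Pi\bar g\|\lesssim\|\mu_N\Pi g\| .
\]
Finally, $\Pi g=Dk-Lk$ and $\|\mu_NDk\|\lesssim N^{-\sigma}\|k\|$. We conclude
by averaging in $w$ and using \eqref{vk}.
\end{proof}

The following estimate plays the role that \cite[Prop.~3.1]{Lau} plays for
KdV.

\begin{prop}[Growth of $\alpha$]\label{p:growth}
Let $u$ be an $H^\infty$ solution of \eqref{eq}. Define
\[
\nu(t):=\sup_{a\in\R,\ y\ge R}|\partial_aU(t,a,y)|,\qquad
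S_{m,\kappa}:=-i\kappa^2\sum_{j=0}^{m-1}
Z_\kappa^jG_\kappa T_hG_\kappa Z_\kappa^{m-1-j}k .
\]
Then, for $0\le t\le R$ and an absolute constant $C$,
\[
\alpha_m(\kappa;t)^2\le\alpha_m(\kappa;0)^2
+C\int_0^t\Big\{(1+\nu)\alpha_m(\kappa)^2+\sum_{K>\kappa}\beta(K)^2
+\av{S_{m,\kappa}}\kappa^2\Big\}\,d\tau .
\]
\end{prop}

\begin{proof}
Let $F=\kappa Z_\kappa^m$, and consider the real functions
\[
\rho(t,a,y):=\|Fk\|^2,\qquad J(t,a,y):=\jb{LFk,Fk}.
\]
They are smooth, and their derivatives are bounded for $y\ge1$ and
$0\le t\le R$. By \eqref{lax},
$\partial_tZ_\kappa=[\mc P,Z_\kappa]-i\kappa G_\kappa T_hG_\kappa$, and so
$\partial_t(Fk)=[\mc P,F]k+S_{m,\kappa}$. As $\mc P$ is skew-adjoint,
\[
\partial_t\rho=-2\Re\jb{F\mc Pk,Fk}+2\Re\jb{S_{m,\kappa},Fk}.
\]

The function $u_-$ extends holomorphically to the lower half-plane, where
$U=2\Re u_-(w)$ and $T_{u_-'}k=u_-'(w)k$. Since $\partial_xk=-\partial_wk$,
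the second formula of \eqref{P} gives
\begin{equation}\label{Pk}
\mc Pk=i\partial_w^2k-2L\partial_wk-2u_-'(w)k .
\end{equation}
Because $k$ is holomorphic in $w$, we have
$\jb{F\partial_w^2k,Fk}=\partial_w^2\rho$ and
$\jb{FL\partial_wk,Fk}=\partial_wJ$, where
$\partial_w=\frac12(\partial_a+i\partial_y)$. Taking real parts, we arrive at
the balance law
\begin{equation}\label{balance}
\partial_t\rho=\partial_a\partial_y\rho+2\partial_aJ+2(\partial_aU)\rho
+2\Re\jb{S_{m,\kappa},Fk}.
\end{equation}

We integrate \eqref{balance} over $\{y>R+t\}$ against
$\omega=p_\kappa(a-a_0)e^{-y/R}$. This weight satisfies
$|\partial_a\omega|\le\kappa^{-1}\omega$ and
$|\partial_a\partial_y\omega|\le\omega$. After integrating by parts, the
boundary terms, including the one due to the motion of the boundary, add up to
\[
\int_{y=R+t}\rho\,(\partial_a\omega-\omega)\,da\le0 .
\]
Therefore
\[
\frac d{dt}\iint\rho\,\omega\le\iint
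\Big\{(2+2\nu)\rho+\tfrac2\kappa|J|+\|S_{m,\kappa}\|^2\Big\}\omega .
\]
The spectral theorem gives
$\kappa^{-1}|J|\le\rho+\sum_{K>\kappa}\kappa K\|E_Kk\|^2$, and \eqref{scales}
gives $\kappa K\av{E_Kk}\kappa^2\le\beta(K)^2$ for $K>\kappa$. It remains to
integrate in time and take the supremum over $a_0$.
\end{proof}

\section{A priori bounds}\label{s:apriori}

To obtain boundedness and equicontinuity at once, we use frequency envelopes
in the manner of \cite{Tao}. An \emph{envelope of order $s$} is a sequence
with $\gamma_1=1$ and
$2^{-s-\frac14}\gamma_N\le\gamma_{2N}\le2^{-s}\gamma_N$. We write
\[
\|u\|_\gamma:=\sup_N\gamma_N^{-1}\nn{P_Nu}N .
\]
Note that $\|u\|_{X^s}\le\|u\|_\gamma$, with equality for $\gamma_N=N^{-s}$.

\begin{thm}\label{t:apriori}
Given $s,A,T>0$, there is a constant $C=C(s,\delta,A,T)$ such that every
$H^\infty$ solution of \eqref{eq} and every envelope $\gamma$ of order $s$
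satisfy
\[
\|u(0)\|_\gamma\le A\quad\Longrightarrow\quad
\sup_{|t|\le T}\|u(t)\|_\gamma\le C .
\]
\end{thm}

The equation is invariant under $u(t,x)\mapsto u(-t,-x)$, so here and in the
next section we consider only $t\ge0$. The main step is a bound in a weaker
norm.

\begin{prop}\label{p:boot}
Let $0<\theta<\frac12$, and let $u$ be an $H^\infty$ solution with
$\|u(0)\|_{X^\theta}\le A$. Then $b_1(u(t))\le C(\theta,\delta,A,T)$ for
$0\le t\le T$.
\end{prop}

\begin{proof}
Let $R\ge T$ be large. Implicit constants in this proof may depend on
$\theta,\delta,A,T$, but not on $R$. Suppose that
\begin{equation}\label{H}
C_\theta b_{R^2}(u(t))\le\tfrac12R^{2\theta}
\end{equation}
on an interval $[0,T_1]\subset[0,T]$. We will show that on this interval
\begin{equation}\label{H2}
b_{R^2}(u(t))\lesssim R^\theta .
\end{equation}
The quantity $b_{R^2}(u(t))$ is continuous in $t$ and is at most $A$ at $t=0$.
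So, once $R$ is fixed sufficiently large, a continuity argument yields
\eqref{H} on all of $[0,T]$, and the proposition follows.

We first draw some consequences of \eqref{H}. It implies $b_1(u)\lesssim R$.
By \eqref{UQ} and the gradient estimate for bounded harmonic functions,
\begin{equation}\label{hnu}
\|h\|_{L^\infty}+\|U(\cdot,\tfrac12)\|_{L^\infty}\lesssim R
\qquad\text{and}\qquad\nu\lesssim1 .
\end{equation}
Lemma~\ref{l:form} gives $L_{u(0)}\ge-C$, so \eqref{R1} and \eqref{hnu} show
that $L\ge-CR$. Thus $|L|\le L+2CR$, and Lemma~\ref{l:form} with $\kappa=1$
yields
\begin{equation}\label{half}
\||L|^{1/2}f\|\lesssim R^{1/2}\|f\|_{H^{1/2}} .
\end{equation}
With $\kappa=R^2$, the same lemma yields $|L|\lesssim D+R^2$. Take
$\sigma=\frac12$ in the definition of $\mu_N$. For $K\ge2$ we have
$\|\mu_NE_K\|\lesssim K^{-1/2}\||L|^{1/2}\mu_N\|$, so these two bounds give
\begin{equation}\label{two}
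\|\mu_NE_K\|\lesssim\Big(\frac{NR}K\Big)^{1/2}
\quad\text{and}\quad
\|\mu_NE_K\|\lesssim\min\Big\{1,\frac{N+R^2}K\Big\}^{1/2}.
\end{equation}

We will apply Gr\"onwall's inequality to
\[
B(t):=1+\alpha_1(R;t)+\sup_{\kappa\ge R}(\kappa/R)^\theta\alpha_2(\kappa;t).
\]
This function is bounded on $[0,T]$, because
$\alpha_2(\kappa)\le\kappa^{-1}\av{L^2k}\kappa$ and $u\in C_tH^\infty$.
Lemma~\ref{l:upper} with $(m,\tau)=(1,0)$ and $(2,\frac12)$ shows that
$B(0)\lesssim1$. By \eqref{beta},
\begin{equation}\label{betaB}
\beta(K)\lesssim(R/K)^\theta B\quad\text{for }K>R .
\end{equation}
For $|\lambda|\le R$ we have $|\lambda|\le\sqrt2R|\lambda/(\lambda+iR)|$.
Hence Lemma~\ref{l:lower} with $\ell=R$, together with \eqref{beta}, gives
\begin{equation}\label{uB}
\nn{P_Nu}R\lesssim B\Big\{1+\sum_{K>R}\|\mu_NE_K\|
\Big(\frac KR\Big)^{\frac12-\theta}\Big\}.
\end{equation}
The first bound in \eqref{two} now yields $\nn{P_Nu}R\lesssim N^{1/2}B$. By
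\eqref{UQ} and \eqref{vk}, it follows that
\begin{equation}\label{hk}
\av{\jb D(hk)}R\lesssim\nn hR+\nn{h'}R\lesssim B .
\end{equation}

Next, we estimate the source terms. Using
$i\kappa G_\kappa k=k-Z_\kappa k$, $\|\kappa G_\kappa\|\le1$,
$\|Z_\kappa\|\le1$, and \eqref{hnu}, we find
\[
\|S_{1,R}\|\lesssim\|hk\|+R\|Z_Rk\|,\qquad
\|S_{2,\kappa}\|\lesssim\|Z_\kappa T_hk\|+R\|Z_\kappa k\| .
\]
In particular, $\av{S_{1,R}}R\lesssim B$. Now let $\kappa\ge R$. Since
$\|Z_\kappa f\|\le\kappa^{-1/2}\||L|^{1/2}f\|$, the bounds \eqref{half} and
\eqref{hk} give $\av{Z_\kappa T_hk}R\lesssim(R/\kappa)^{1/2}B$. Decomposing
$k$ spectrally and using \eqref{beta} and \eqref{betaB}, we also have
\[
R\av{Z_\kappa k}R\lesssim\frac R\kappa\alpha_1(R)
+\sum_{K>R}R\Big(\frac K\kappa\Big)^{1/2}\Big(\frac KR\Big)^{1/2}
\frac{\beta(K)}K\lesssim\Big(\frac R\kappa\Big)^{1/2}B .
\]
Therefore
$\av{S_{2,\kappa}}\kappa\le\av{S_{2,\kappa}}R\lesssim(R/\kappa)^\theta B$.

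We insert these bounds, \eqref{hnu}, and \eqref{betaB} into
Proposition~\ref{p:growth}. This gives
$B(t)^2\lesssim1+\int_0^tB^2\,d\tau$, and so $B\lesssim1$ on $[0,T_1]$.

Finally, we return to \eqref{uB} with the second bound in \eqref{two}:
\[
\nn{P_Nu}1\le R^{1/2}\nn{P_Nu}R
\lesssim R^{1/2}\Big(\frac{N+R^2}R\Big)^{\frac12-\theta}
=R^\theta(N+R^2)^{\frac12-\theta}.
\]
This is \eqref{H2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:apriori}]
Fix $R\ge T$, and apply Proposition~\ref{p:boot} with
$\theta=\min\{s,\frac14\}$. Uniformly on $[0,T]$, we obtain \eqref{N} with
$\sigma=\frac12$, as well as $\nu\lesssim1$ and
$\|h\|_{W^{j,\infty}}\lesssim_j1$.

We claim the following. Suppose that \eqref{N} holds uniformly on $[0,T]$ for
some $\sigma\ge\frac12$. Let $\tilde\gamma$ be a sequence with
$\tilde\gamma_1=1$ and
$2^{-c_2}\tilde\gamma_N\le\tilde\gamma_{2N}\le2^{-c_1}\tilde\gamma_N$, where
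$0<c_1\le c_2<\sigma$. If $\|u(0)\|_{\tilde\gamma}\le A$, then
$\|u(t)\|_{\tilde\gamma}\lesssim1$ on $[0,T]$.

To see this, note first that
\begin{equation}\label{env}
N^{-\sigma}+\sum_K\min\{K/N,1\}^\sigma\tilde\gamma_K\lesssim\tilde\gamma_N .
\end{equation}
Fix an integer $m\ge2\sigma+1$, and let
$B(t)=\sup_\kappa\alpha_m(\kappa;t)/\tilde\gamma_\kappa$. This function is
bounded, because $\alpha_m(\kappa)\le\kappa^{1-m}\av{L^mk}\kappa$. By
Lemma~\ref{l:upper} and \eqref{env}, $B(0)\lesssim1$.

In each summand of $S_{m,\kappa}$, one of the two powers of $Z_\kappa$ has
exponent at least $\sigma$. For $j\ge\sigma$ we have
$\|Z_\kappa^j\jb L^{-\sigma}\|\le\kappa^{-\sigma}$. By \eqref{N}, the operator
$\jb L^\sigma T_h\jb L^{-\sigma}$ is bounded and
$\|\jb L^\sigma k\|\lesssim\|k\|$. Hence
$\av{S_{m,\kappa}}\kappa\lesssim\kappa^{-\sigma}\le\tilde\gamma_\kappa$.
Proposition~\ref{p:growth} now gives $B(t)^2\lesssim1+\int_0^tB^2\,d\tau$, and
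so $\beta(K)\lesssim\tilde\gamma_K$ on $[0,T]$.

By \eqref{N}, we have
$\|\mu_NE_K\|\lesssim\min\{(K/N)^\sigma,(N/K)^{1/2}\}$. Thus
Lemma~\ref{l:lower} with $\ell=N$, \eqref{beta}, and \eqref{env} yield
\[
\nn{P_Nu}N\lesssim_RN^{-\sigma}+\sum_K\min\{K/N,1\}^\sigma\beta(K)
\lesssim\tilde\gamma_N ,
\]
which proves the claim.

Now let $s_j=\min\{s,j/4\}$. The claim with $\sigma=\frac12$ and
$\tilde\gamma_N=N^{-s_1}$ bounds $u$ in $X^{s_1}$. If $u$ is bounded in
$X^{s_j}$, then Lemma~\ref{l:equiv} gives \eqref{N} with
$\sigma=\max\{\frac12,s_j+\frac38\}>s_j+\frac14$, and so the claim bounds $u$
in $X^{s_{j+1}}$. After finitely many steps $s_j=s$. One further application,
with $\tilde\gamma=\gamma$, completes the proof.
\end{proof}

\section{Convergence in the sense of distributions}\label{s:weak}

In this section we show that weak convergence of the initial data is inherited
by the solutions.

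\begin{thm}\label{t:weak}
Let $s>0$, and let $u_n$ be $H^\infty$ solutions of \eqref{eq} with
$u_n(0)\wto u_0$. Then there is a curve $u(t)$, depending only on $u_0$, such
that $u_n(t_n)\wto u(t)$ whenever $t_n\to t$.
\end{thm}

We work on a fixed interval $[0,T]$. The nonlinearity has no meaning in the
limit, so we retain the identities of Proposition~\ref{p:W} instead. The
natural domain for \eqref{R2} is the Hilbert space
\[
Y:=\{f\in H^{1/2}_+:xf\in H^{-1/2}\}.
\]
Smooth frequency truncation shows that $Y_0$ is dense in $Y$. The embedding
$Y\subset L^2_+$ is compact, by Rellich's theorem applied to $\hat f$.

\begin{lem}[Compactness]\label{l:compact}
Under the hypotheses of Theorem~\ref{t:weak}, there are a subsequence, a curve
$u(t)$ with $u(0)=u_0$, and a strongly continuous family of unitary operators
$W(t)$ on $L^2_+$ such that, on $[0,T]$:
\begin{enumerate}
\item[(i)] $\|u(t)\|_{X^s}$ is bounded, and $u_n(t_n)\wto u(t)$ whenever
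$t_n\to t$;
\item[(ii)] $W$ and $W^*$ are uniformly bounded on $H^{\pm1/2}_+$ and on $Y$;
\item[(iii)] with $\Lambda=W^*L_uW$, the identity \eqref{R1} holds on
$H^{1/2}_+$ and \eqref{R2} holds on $Y$, both with values in $H^{-1/2}_+$.
\end{enumerate}
\end{lem}

\begin{proof}
By Theorem~\ref{t:apriori}, the functions $u_n(t)$ are uniformly bounded in
$X^s$. Fix $\frac12<\sigma<\min\{1,s+\frac12\}$. By \eqref{R1} and \eqref{UQ},
the operators $\Lambda_n(t)-L_{u_n(0)}$ are uniformly bounded on $L^2_+$.
Interpolation and \eqref{N} then give
\[
\|W_nf\|_{H^\tau}\approx\|\jb{\Lambda_n}^\tau f\|
\approx\|\jb{L_{u_n(0)}}^\tau f\|\approx\|f\|_{H^\tau}
\quad\text{for }|\tau|\le\sigma .
\]
Together with \eqref{R2}, this gives $\|W_nf\|_Y\approx\|f\|_Y$ on $Y_0$. So
$W_n$ and $W_n^*$ are uniformly bounded on $Y$, and \eqref{R2} extends to $Y$.

Fix $w$, and let $f_n(t)=W_n(t)^*k_w$. This sequence is bounded in $H^\sigma$.
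By \eqref{Pk}, \eqref{UQ}, and $|u_-'(w)|=\frac12|\nabla U|$, the derivatives
$\partial_tf_n=-W_n^*\mc P_nk_w$ are bounded in $H^{-1/2}$. Hence the $f_n$
are equicontinuous in $t$ with values in $H^{1/2}$. By \eqref{R1}, the
functions $\jb{L_{u_n(t)}k,k}=\jb{\Lambda_nf_n,f_n}$ are then equicontinuous.
In view of \eqref{k}, so are the functions $t\mapsto U_n(t,a,y)$.

On the compact set $\{\|u\|_{X^s}\le C\}$, the functionals $u\mapsto U(a,y)$
with rational $a,y$ are continuous and separate points, so they generate the
topology. Also, the corresponding $k_w$ span a dense subspace of $L^2_+$. By
the Arzel\`a--Ascoli theorem, we may therefore pass to a subsequence for which
(i) holds and $W_n(t)\to W(t)$ in the weak operator topology for every $t$,
with $W$ weakly continuous.

Since $Y\subset L^2_+$ is compact and dense, $W_n\to W$ and $W_n^*\to W^*$
strongly on $L^2_+$. Thus $W$ is unitary, is strongly continuous, and
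satisfies (ii). By the bounds on $H^{\pm\sigma}_+$, the convergence is also
strong on $H^{\pm1/2}_+$.

Lastly, $\jb{u_n(t)f,g}\to\jb{u(t)f,g}$ for $f,g\in C_c^\infty$, and hence for
$f,g\in H^{1/2}$ by Lemma~\ref{l:form}. Moreover, $Qu_n\to Qu$ boundedly and
pointwise. We may thus pair \eqref{R1} and \eqref{R2} with elements of
$H^{1/2}_+$ and pass to the limit by dominated convergence. This gives (iii).
\end{proof}

\begin{prop}[Uniqueness of limits]\label{p:unique}
Let $(u,W)$ and $(\tilde u,\tilde W)$ be two pairs furnished by
Lemma~\ref{l:compact}, possibly from different sequences. If
$u(0)=\tilde u(0)$, then $u=\tilde u$ on $[0,T]$.
\end{prop}

\begin{proof}
Let $\|\cdot\|_*$ be the larger of the operator norms on $H^{1/2}_+$ and
$H^{-1/2}_+$; it is invariant under taking adjoints. Consider the unitary
operator $V(t):=\tilde W(t)W(t)^*$. As the initial data agree, \eqref{R1}
gives
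\begin{equation}\label{diff}
\tilde\Lambda(t)-\Lambda(t)=\int_0^t\tilde W^*
\big\{[V,T_{Qu}]+T_{Q(u-\tilde u)}V\big\}W\,d\tau .
\end{equation}
In particular,
$d(t):=\sup_{\tau\le t}\|\tilde\Lambda(\tau)-\Lambda(\tau)\|_*$ is bounded on
$[0,T]$. By the definition of $\Lambda$ and by \eqref{R2},
\begin{align*}
L_{\tilde u}V-VL_u&=\mc F:=\tilde W(\tilde\Lambda-\Lambda)W^*
&&\text{on }H^{1/2}_+,\\
xV-Vx&=\mc E:=-2\tilde W\Big(\int_0^t(\tilde\Lambda-\Lambda)\,d\tau\Big)W^*
&&\text{on }Y .
\end{align*}
Both $\|\mc E\|_*$ and $\|\mc F\|_*$ are $O(d(t))$.

Multiplication by $k=k_w$ maps $H^{1/2}_+$ into $Y$. So for $f\in H^{1/2}_+$
we have $(x-w)Vkf=Vf+\mc Ekf$, that is,
\begin{equation}\label{Vk}
[V,k]=k\,\mc E\,k .
\end{equation}
Exchanging the roles of the two pairs gives the same identity for $V^*$, with
another operator of norm $O(d(t))$ in place of $\mc E$.

We first show that $d$ controls the difference of the harmonic extensions:
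\begin{equation}\label{UU}
\sup_a|U(t,a,y)-\tilde U(t,a,y)|\lesssim_yd(t)\quad\text{for every }y>0 .
\end{equation}
The orthogonal complement of $\Theta L^2_+$ in $L^2_+$ is $\C k$. Thus the
orthogonal projection onto $\C k$ is $\pi_w=1-T_\Theta T_\Theta^*$. Since
$\Theta=1-2iyk$, the identity \eqref{Vk} and its analogue for $V^*$ give
$\|[V,\pi_w]\|_*\lesssim_yd$. Therefore
\[
Vk=\pi_wVk+[V,\pi_w]k=ck+r,\qquad |c|\le1,\qquad\|r\|_{H^{1/2}}\lesssim_yd .
\]
As $V$ is unitary, $1-|c|\lesssim_yd$. It follows that, uniformly in $a$,
\[
\jb{L_uk,k}=\jb{L_{\tilde u}Vk,Vk}-\jb{\mc Fk,Vk}
=\jb{L_{\tilde u}k,k}+O_y(d).
\]
By \eqref{k}, this is \eqref{UU}.

It remains to prove that $d\equiv0$. For $\delta=\infty$ this is immediate
from \eqref{diff}, so suppose that $\delta<\infty$. The symbol of $Q$ is
$2i\xi|\xi|\sum_{n\ge1}e^{-2n\delta|\xi|}$, and the multiplier
$2i\xi|\xi|e^{-y|\xi|}$ has convolution kernel $\frac4\pi\Re(x+iy)^{-3}$. With
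$y_n=(2n-1)\delta$, we obtain
\begin{equation}\label{Qrep}
Qu=\phi+\bar\phi,\qquad
\phi:=\frac2\pi\sum_{n\ge1}\int U(a,\delta)\,k_{a-iy_n}^3\,da .
\end{equation}
Applying this formula to $u-\tilde u$ and using \eqref{UU}, we see that
\begin{equation}\label{T1}
\|T_{Q(u-\tilde u)}\|_*\lesssim\|Q(u-\tilde u)\|_{W^{1,\infty}}\lesssim d .
\end{equation}

To estimate the commutator in \eqref{diff}, note that Plancherel's theorem in
$a$ gives
\[
\int\|\varphi(\cdot-a)f\|_{H^{\pm1/2}}^2\,da
=\iint\jb{\xi+\xi'}^{\pm1}|\hat\varphi(\xi')|^2|\hat f(\xi)|^2\,d\xi\,d\xi'
\le\|\varphi\|_{H^{1/2}}^2\|f\|_{H^{\pm1/2}}^2 .
\]
By \eqref{Vk}, $[V,k^3]=\sum_{j=1}^3k^j\mc Ek^{4-j}$. Also,
$\|k^j\|_{H^{1/2}}\lesssim y^{\frac12-j}$ for $y\ge\delta$. By Cauchy--Schwarz
in $a$, we deduce that
\begin{align*}
\int|\jb{[V,k^3]f,g}|\,da
&\le\|\mc E\|_*\sum_{j=1}^3\int\|k^{4-j}f\|_{H^{\pm1/2}}
\|\bar k^jg\|_{H^{\mp1/2}}\,da\\
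&\lesssim y^{-3}d\,\|f\|_{H^{\pm1/2}}\|g\|_{H^{\mp1/2}}
\end{align*}
for $f,g\in H^{1/2}_+$. As $U(\cdot,\delta)$ is bounded, summing over $y=y_n$
yields $\|[V,T_\phi]\|_*\lesssim d$. The same bound holds for $V^*$, and
$[V,T_{\bar\phi}]=-[V^*,T_\phi]^*$. Hence $\|[V,T_{Qu}]\|_*\lesssim d$.

Combining this with \eqref{diff} and \eqref{T1}, we obtain
$d(t)\lesssim\int_0^td(\tau)\,d\tau$. So $d\equiv0$, and \eqref{UU} gives
$u=\tilde u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:weak}]
Lemma~\ref{l:compact} applies to every subsequence, and by
Proposition~\ref{p:unique} the resulting limit is determined by $u_0$.
\end{proof}

\section{The data-to-solution map}\label{s:wp}

We can now construct $\Phi$. The envelopes of Section~\ref{s:apriori} supply
the equicontinuity needed for convergence in norm.

\begin{proof}[Proof of Theorem~\ref{t:main}]
We start with two observations. First, any compact set $\mc Q\subset X^s$ is
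bounded in $\|\cdot\|_\gamma$ for some envelope of order $s$ with
$N^s\gamma_N\to0$. Indeed, the numbers
\[
\eps_N:=\frac1N+\sup_{u\in\mc Q}\,\sup_{M\ge N}M^s\nn{P_Mu}M
\]
decrease to zero, and we may take
$\gamma_N=\eps_1^{-1}N^{-s}\max_{M\le N}(M/N)^{1/4}\eps_M$.

Second, fix a real Schwartz function $\varphi$ with $\varphi(0)=1$ and
$\hat\varphi$ supported in $[-\frac14,\frac14]$. For $u_0\in X^s$, let
\[
u_{0,n}:=\varphi(x/n)\sum_{M\le n}P_Mu_0\in H^\infty .
\]
We have $P_N[\varphi(x/n)P_Mu_0]=0$ unless $M\approx N$. Hence
$\|u_{0,n}\|_\gamma\lesssim_s\|u_0\|_\gamma$ for every envelope of order $s$,
and $u_{0,n}\wto u_0$.

The second observation shows that at most one map satisfies (i) and (ii). We
define $\Phi(t,u_0)$ to be the curve provided by Theorem~\ref{t:weak} for the
data $u_{0,n}$. This definition does not involve $s$. It satisfies (i), as one
sees by applying Theorem~\ref{t:weak} to a constant sequence. By Fatou's
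lemma, Theorem~\ref{t:apriori} extends to $\Phi$:
\begin{equation}\label{Phibd}
\|u_0\|_\gamma\le A\quad\Longrightarrow\quad
\sup_{|t|\le T}\|\Phi(t,u_0)\|_\gamma\le C(s,\delta,A,T).
\end{equation}
Thus $\Phi$ is bounded on bounded sets. By the first observation, it takes
values in $X^s$.

To prove (ii), fix a metric for distributional convergence on a sufficiently
large ball. By construction, there are $v_n\in H^\infty$, bounded in $X^s$,
such that $v_n$ is within $1/n$ of $u_n$ and $\Phi(t_n,v_n)$ is within $1/n$
of $\Phi(t_n,u_n)$. Then $v_n\wto u$, and Theorem~\ref{t:weak} gives (ii). The
group property and translation covariance hold for $H^\infty$ data, and they
extend to $X^s$ by (ii).

We turn to continuity in norm. Let $t_n\to t$, and let $u_n\to u$ in $X^s$.
Choose $\gamma$ for the compact set $\{u_n\}\cup\{u\}$. By \eqref{Phibd},
\[
\|\Phi(t_n,u_n)-\Phi(t,u)\|_{X^s}\lesssim M^s\gamma_M
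+\max_{N\le M}N^s\|P_N[\Phi(t_n,u_n)-\Phi(t,u)]\|_{L^\infty}
\]
for every $M$. So it suffices to show that
$P_N[\Phi(t_n,u_n)-\Phi(t,u)](a_n)\to0$ for each $N$ and each sequence
$a_n\in\R$. Any subsequence has a further subsequence along which
$u(\cdot+a_n)\wto v$ for some $v$. Since $\|v\|_\gamma<\infty$, we have
$v\in X^s$. Also $u_n(\cdot+a_n)\wto v$. By (ii) and translation covariance,
both $P_N\Phi(t_n,u_n)(a_n)$ and $P_N\Phi(t,u)(a_n)$ converge to
$P_N\Phi(t,v)(0)$, as required.

Finally, let $s>\frac12$. The bound $\nn{P_Nu}1\lesssim N^{\frac12-s}$ is then
summable in $N$. So the approximating $H^\infty$ solutions are bounded in
$\nn\cdot1$ and converge in $L^2_{\mathrm{loc}}$ at each time. The operator
$\partial_x|D|$ sends test functions to functions that are $O(\jb x^{-2})$,
and the term $Qu$ converges boundedly and pointwise. We may therefore pass to
the limit in the weak form of \eqref{eq}.
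\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:data}]
For $N\ge2$ the kernel of $P_N$ has mean zero. Hence
$\nn{P_NV}N\le\nn{P_NV}1\lesssim N^{-\eta}$. Also
$\nn{P_Nq}N\le N^{-1/2}\|P_Nq\|\lesssim N^{-r-\frac12}$. Thus $V+q\in X^s$.

In the quasi-periodic case, the map
$\vartheta\mapsto F(\vartheta+\omega\,\cdot)$ is continuous into $L^\infty$
and bounded in $C^\eta$. It is therefore continuous into $X^s$, and we may
take $F_t(\vartheta)=\Phi(t,F(\vartheta+\omega\,\cdot))$.
\end{proof}

\section{Example: a focusing chirp}\label{s:chirp}

Under the linear flow, the waves making up $\cos(x^2/4)$ on the right
half-line all reach the origin at time $1$. Data of this kind are familiar
from the study of dispersive blow-up \cite{BS}. For BO, we will see that the
nonlinearity transfers the singularity to low frequencies.

\begin{proof}[Proof of Theorem~\ref{t:sharp}(i)]
Let $v=\eps\cos(x^2/4)$ and $v_n=\chi(x/n)v$. Take $w=-i$, and set
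$f_n=W_n(1)^*k_w$. As $Q=0$, we have $\Lambda_n\equiv L_{v_n}$. So \eqref{k}
gives
\begin{equation}\label{Uf}
\frac1\pi\int\frac{u_n(1,x)}{1+x^2}\,dx
=\frac12-\frac{\jb{L_{v_n}f_n,f_n}}{\|f_n\|^2}
\le\frac12+\eps-\frac{\jb{Df_n,f_n}}{\|f_n\|^2}.
\end{equation}

For $g\in Y_0$ we have $\jb{(x-\bar w)g,k_w}=\int g=0$. By \eqref{R2}, it
follows that $\jb{(x-\bar w-2L_{v_n})g,f_n}=0$ for all $g\in Y_0$. In Fourier
variables, this reads
\[
\partial_\xi\hat f_n=-(1+2i\xi)\hat f_n+2i\,\widehat{v_nf_n}
\quad\text{for }\xi>0 .
\]
Hence $f_n=\hat f_n(0+)f_0+\mc K(v_nf_n)$, where
\[
\hat f_0(\xi)=e^{-\xi-i\xi^2}1_{\xi>0},\qquad
\widehat{\mc Kg}(\xi)=2i\,1_{\xi>0}\int_0^\xi
e^{-(\xi-\zeta)-i(\xi^2-\zeta^2)}\hat g(\zeta)\,d\zeta .
\]
We have $\|\mc K\|\le2$. For $\eps<\frac12$, this forces $\hat f_n(0+)\ne0$.
Since \eqref{Uf} is homogeneous in $f_n$, we may normalize $\hat f_n(0+)=1$.
Multiplication by $v_n$ converges strongly to multiplication by $v$, and so
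\[
f_n\to f:=f_0+\mc K\sum_{j\ge0}(v\mc K)^j(vf_0)\quad\text{in }L^2 .
\]
By \eqref{Uf} and Fatou's lemma, it suffices to show that $f\notin H^{1/2}$.

Let $\mc B=(L^2,H^1)_{1/2,\infty}$ be the Besov space with norm
$\|g\|+\sup_{r\ge1}r^{1/2}\|\hat g\|_{L^2(|\xi|>r)}$. By Young's inequality,
$\mc K$ is bounded on $L^2$ and on $H^1$. The function $\widehat{\mc Kg}$
vanishes at $\xi=0$, so differentiating its formula gives
$\|x\mc Kg\|\lesssim\|g\|_{H^1}$. As $|v|\le\eps$ and $|v'|\le\eps|x|$, the
operator $v\mc K$ has norm $O(\eps)$ on both $L^2$ and $H^1$. By
interpolation, $\mc K$ is bounded on $\mc B$, and $v\mc K$ has norm $O(\eps)$
there.

It remains to compute the term $j=0$. Completing the square gives
\begin{equation}\label{fresnel}
\widehat{e^{\pm ix^2/4}g}\,(\zeta)
=\sqrt2\,e^{\pm i\pi/4}e^{\mp i\zeta^2}\big(e^{\mp iD^2}g\big)(\pm2\zeta).
\end{equation}
The functions $e^{\mp iD^2}f_0$ are bounded. Two integrations by parts show
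that they equal $i/(\sqrt{2\pi}\,x)+O(x^{-2})$ as $|x|\to\infty$. Thus
$|\widehat{vf_0}(\zeta)|\lesssim\eps\jb\zeta^{-1}$, which gives
$\|vf_0\|_{\mc B}\lesssim\eps$. Moreover,
\[
e^{i\zeta^2}\widehat{vf_0}(\zeta)
=\eps\,\frac{c_1+c_2e^{2i\zeta^2}}{\zeta}+O(\eps\zeta^{-2})
\quad\text{as }\zeta\to+\infty,
\]
where $c_1\ne0$ and $c_2$ are absolute constants. We insert this into the
formula for $\mc K$, and integrate by parts in the oscillatory term. The
result is
\[
\widehat{\mc K(vf_0)}(\xi)=2ic_1\eps\,e^{-i\xi^2}\xi^{-1}+O(\eps\xi^{-2})
\quad\text{as }\xi\to+\infty .
\]
The terms with $j\ge1$ contribute $O(\eps^2)$ in $\mc B$. Altogether,
\[
\liminf_{r\to\infty}r^{1/2}\|\hat f\|_{L^2(\xi>r)}\ge2|c_1|\eps-C\eps^2>0
\]
for small $\eps$. Therefore $f\notin H^{1/2}$.
\end{proof}

The case of finite depth follows by rescaling this example to high
frequencies, where ILW is close to BO.

\begin{proof}[Proof of Theorem~\ref{t:sharp}(ii)]
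By \eqref{fresnel}, $\|\hat v_n\|_{L^\infty}\lesssim\eps\|\hat\chi\|_{L^1}$
uniformly in $n$. For $\varrho\in2^\Z$, let $\dot P_\varrho$ have symbol
$\psi(\xi/\varrho)-\psi(2\xi/\varrho)$. By Cauchy--Schwarz in Fourier
variables,
\[
\Big|\int gp_1\,dx\Big|
\lesssim\sum_\varrho\varrho^{1/2}e^{-\varrho/2}\|\dot P_\varrho g\|
\lesssim\sup_\varrho\varrho^{-1/2}\|\dot P_\varrho g\| .
\]
So for each small $\eps>0$, part (i) provides an $H^\infty$ solution $z$ of BO
and a number $\varrho\in2^\Z$ with
\[
\|\hat z(0)\|_{L^\infty}\lesssim\eps\qquad\text{and}\qquad
\varrho^{-1/2}\|\dot P_\varrho z(1)\|\ge\eps^{-1}.
\]

For large dyadic $\lambda$, let $z_\lambda$ solve \eqref{eq} with depth
$\lambda\delta$ and initial data $z(0)$. At this depth, $Q$ is skew-adjoint
with norm $O((\lambda\delta)^{-2})$ on $L^2$. The $L^2$ energy estimate gives
\[
\tfrac d{dt}\|z_\lambda-z\|^2\lesssim\|z'\|_{L^\infty}\|z_\lambda-z\|^2
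+(\lambda\delta)^{-2}\|z\|\,\|z_\lambda-z\| ,
\]
and so $z_\lambda(1)\to z(1)$ in $L^2$ as $\lambda\to\infty$.

The function $u_\lambda(t,x)=\lambda z_\lambda(\lambda^2t,\lambda x)$ solves
\eqref{eq} with depth $\delta$. Its initial data satisfy
\[
\|u_\lambda(0)\|_{X^0}\le\sup_NN^{-1/2}\|P_Nu_\lambda(0)\|
\lesssim\|\hat z(0)\|_{L^\infty}\lesssim\eps .
\]
On the other hand, considering only the frequency $N=\lambda\varrho$, we find
\[
\|u_\lambda(\lambda^{-2})\|_{X^0}^2
\ge\int\lambda p_{\lambda\varrho}(x/\lambda)\,
|\dot P_\varrho z_\lambda(1,x)|^2\,dx
\to\frac{\|\dot P_\varrho z(1)\|^2}{\pi\varrho}\ge\frac1{\pi\eps^2}
\]
as $\lambda\to\infty$. To conclude, let $\eps\to0$ and choose
$\lambda=\lambda(\eps)\ge\eps^{-1}$ sufficiently large.
\end{proof}

\end{document}
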